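\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{gowers}{Gowers's local inverse theorem}
\newtheorem*{vino}{Vinogradov's lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Quantitative Bounds in the Nilpotent Roth Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

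\begin{document}
\maketitle

\begin{abstract}
Let $a,b$ be elements of a finitely generated nilpotent group. We show that a subset of the ball of radius $N$ containing no triple $x,\ a^nx,\ b^nx$ with $n\neq0$ has density $O((\log\log\log N)^{-1/40})$, whatever the step of the group. This makes effective the Roth case of Leibman's nilpotent Szemer\'edi theorem. The main tool is a Weyl inequality, with polynomial bounds, for unitary representations of nilpotent groups of arbitrary step.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL96} is the commutative case of a theorem about nilpotent groups. Leibman \cite{Lei98} proved that if $g_1,\dots,g_k$ are polynomial sequences in a nilpotent group, all trivial at $0$, then every set of positive density contains a configuration
\begin{equation}\label{eq:leibman}
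x,\quad g_1(n)x,\quad\dots,\quad g_k(n)x\qquad\text{with}\quad n\in\Z\setminus\{0\}.
\end{equation}
Both theorems were proved by ergodic theory, and neither proof supplies a bound.

In response to a question of Gowers, Prendiville \cite{Pre17} obtained bounds for homogeneous polynomial progressions in $\Z$, and many further commutative cases have since been treated. As far as we know, there is no quantitative form of Leibman's theorem covering three-point configurations in general nilpotent groups, or even in the Heisenberg group. We prove one for the configuration of the `nilpotent Roth theorem' \cite{BL02}.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated nilpotent group, let $B_G(N)$ be the ball of radius $N\geq100$ in a word metric, and let $a,b\in G$. If $A\subset B_G(N)$ contains no configuration
\begin{equation}\label{eq:corner}
x,\quad a^nx,\quad b^nx\qquad\text{with}\quad n\in\Z\setminus\{0\},
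\end{equation}
then
\[
|A|\ll|B_G(N)|(\log\log\log N)^{-1/40}.
\]
The implied constant depends only on $G$, the word metric, $a$ and $b$.
\end{theorem}

For $G=\Z$ this contains Roth's theorem, and for $G=\Z^2$ the corners theorem of Ajtai and Szemer\'edi \cite{AS74}. We call \eqref{eq:corner} a \emph{corner} in any group. The proof also gives a recurrence theorem which is uniform over all systems of a given step.

\begin{corollary}\label{cor:ergodic}
Let $T,S$ be invertible measure-preserving transformations of a probability space $(\Omega,\mathbb P)$ which generate a nilpotent group of step at most $s$. Let $\mathbb P(A)\geq\delta$, and put $N=\exp\exp\exp(C_s\delta^{-40})$. Then there is an integer $0<|n|\leq N$ with
\[
\mathbb P(A\cap T^{-n}A\cap S^{-n}A)\geq1/N.
\]
\end{corollary}

Some hypothesis like nilpotency is needed. Even the qualitative conclusion fails for suitable actions of every finitely generated solvable group that is not virtually nilpotent \cite{BL04}.

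In coordinates, we obtain bounds for polynomial configurations whose shape depends on the base point. Give the coordinates of $\Z^d$ positive integer weights $w_1,\dots,w_d$. Call a map $T:\Z^d\to\Z^d$ \emph{triangular} if $T(x)_i=x_i+p_i(x_1,\dots,x_{i-1})$ for each $i$, where $p_i$ is an integer polynomial of weighted degree less than $w_i$.

\begin{corollary}\label{cor:triangular}
Let $T,S$ be triangular. A subset of $[N^{w_1}]\times\dots\times[N^{w_d}]$ containing no triple $x,T^nx,S^nx$ with $n\neq0$ has density $O_{T,S,\mathbf w}((\log\log\log N)^{-1/40})$.
\end{corollary}

This covers $(x,y),\ (x+n,y),\ (x,y+nP(x))$ for every $P\in\Z[x]$, as well as the Heisenberg corners
\begin{equation}\label{eq:heis}
(x,y,z),\quad(x+n,y,z),\quad(x,y+n,z+nx).
\end{equation}
There is also a bound in the corresponding case of the nilpotent van der Waerden theorem \cite{BL03}.

\begin{corollary}\label{cor:colour}
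Let $a,b$ generate a nilpotent group of step at most $s$. In any $r$-colouring of the words in $a,b$ of length at most $\exp\exp\exp(C_sr^{40})$, viewed as group elements, there is a monochromatic corner.
\end{corollary}

Our results stop well short of a quantitative form of \eqref{eq:leibman} in general; \S\ref{sec:longer} explains why. We also expect the true bound to be much stronger.

\begin{conjecture}
In Theorem \ref{thm:main} one has $|A|\ll|B_G(N)|\exp(-(\log N)^c)$ for some $c>0$.
\end{conjecture}

For commuting $a$ and $b$, a triple logarithmic bound was first obtained by Shkredov \cite{Shk1}, who then removed one logarithm \cite{Shk2}. The conjectured shape was reached in that case by Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}, and a bound of the same shape for arithmetic progressions of every length appears in the preprint \cite{OAI}. For polynomial configurations in $\Z$, the work of Prendiville \cite{Pre17} was followed by that of Peluse and Prendiville \cite{PP}, Peluse \cite{Pel}, Altman and Sawhney \cite{AltS} and Bychawski, G{\l}owacki and Spyrydonov \cite{BGS}, among others. Kravitz, Kuca and Leng \cite{KKL} treat corners in $\Z^2$ with polynomial side length. All of these results concern commuting translations.

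On the non-commutative side, Bergelson and Leibman \cite{BL02} proved convergence of the ergodic averages attached to \eqref{eq:corner}, and Zorin-Kranich \cite{ZK} extended Leibman's theorem to IP sets. The closest quantitative work known to us is the circle method of Ionescu, Magyar, Mirek and Szarek \cite{IMMS}, which includes a Weyl inequality for single averages in groups of step two.

We follow the outline of Shkredov's density increment argument, as presented by Green \cite{Gre}. As in \cite{Pre17}, Gowers's local inverse theorem is used to pass to subprogressions. The new ingredients are the Weyl inequality (Theorem \ref{thm:weyl}) and the substitute for a product structure that it provides (Proposition \ref{prop:split}). An outline is given in \S\ref{sec:structure}.

All the results above follow from one statement about free nilpotent groups. Fix $s\geq1$. Let $F$ be the free nilpotent group of step $s$ on two generators $a,b$, let $|\gamma|$ denote word length, and let $B(R)=\{\gamma\in F:|\gamma|\leq R\}$. The \emph{height} is the homomorphism $\hgt:F\to\Z$ with $\hgt(a)=\hgt(b)=1$.

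\begin{theorem}\label{thm:free}
For each $N\geq100$ there is a probability measure $\mu$ on $B(N)$ such that every corner-free set $A\subset F$ has $\mu(A)\ll_s(\log\log\log N)^{-1/40}$.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{thm:main} and its corollaries]
In each case $F$ acts on the space in question, for a suitable $s$. For Corollary \ref{cor:triangular} one can take $s=\max w_i$. Indeed, triangular maps act faithfully by composition on the polynomials of weighted degree at most $s$, and $p\circ T-p$ has smaller weighted degree than $p$. For a point $x$, put $A_x=\{\gamma\in B(N):\gamma x\in A\}$. A corner in $A_x$ yields a configuration in $A$.

In Theorem \ref{thm:main} and Corollary \ref{cor:triangular} we have $|A|=\sum_x\mu(A_x)$, where only the points $x\in B(N)A$ contribute. In the first case these lie in $B_G(O(N))$, which has size $O(|B_G(N)|)$ by \cite{Bass,Gui}. In the second, induction on $i$ shows that their $i$th coordinates are $O(N^{w_i})$. Both results follow. For Corollary \ref{cor:colour}, pull the colouring back to $F$ and take a colour of measure at least $1/r$.

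For Corollary \ref{cor:ergodic}, use a radius $N'=\exp\exp\exp(O_s(\delta^{-40}))$ for which the bound in Theorem \ref{thm:free} is less than $\delta/2$. The mean of $\mu(A_x)$ is $\mathbb P(A)$, so $A_x$ contains a corner with probability at least $\delta/2$. Comparing heights, a corner in $B(N')$ has $|n|\leq2N'$. There are therefore only $(N')^{O_s(1)}$ such corners, and the union bound completes the proof.
\end{proof}

\section{The structure of our argument}\label{sec:structure}

Call the cosets $\langle a\rangle x$ and $\langle b\rangle x$ the \emph{$a$-lines} and \emph{$b$-lines} of $F$. Each line $\ell$ has exactly one point $\ell(h)$ of height $h$. If $\ell_x$ and $m_x$ are the $a$-line and $b$-line through $x$, then the corners based at $x$ are the triples $x,\ \ell_x(h),\ m_x(h)$ with $h\neq\hgt(x)$.

An \emph{$a$-function} is a function on $F$ that is constant on $a$-lines. We define \emph{$b$-functions} and \emph{height functions} in the same way, and call these the three \emph{types}. A \emph{cell} is a set $E=X\cap Y\cap Z$, given together with $X,Y,Z$, where $1_X$ is an $a$-function, $1_Y$ is a $b$-function and $1_Z$ is a height function.

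In $\Z^2$, Shkredov shows that a corner-free subset of a pseudorandom cell has larger density on a smaller cell. He then restores pseudorandomness by Fourier analysis, on passing to a subgrid. Two difficulties already arise for the Heisenberg corners \eqref{eq:heis}.

First, a grid in $\Z^2$ is a product of its rows and columns. In the Heisenberg group the commutator of $a^i$ and $b^j$ moves $z$ by $\pm ij$. Hence the graph recording which $a$-lines meet which $b$-lines has no four-cycles, and there are no grids. We show instead that this graph is an expander, once congruence and size obstructions are removed. This is deduced from Theorem \ref{thm:weyl}: if an almost $a$-invariant vector correlates with an almost $b$-invariant vector, then each correlates with a vector almost invariant under both $a^r$ and $b^r$, for some small $r$.

Second, the three types of function can be dependent in ways that linear phases do not detect. For example,
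\[
(2z+y^2)-\bigl(2(z-xy)-x^2\bigr)=(x+y)^2
\]
is a relation between an $a$-function, a $b$-function and a height function. Gowers's local inverse theorem removes the height function from any such dependence, and the expansion property deals with what remains. The conclusion is that a set which is not pseudorandom has varying density on certain smaller regions, which we call \emph{slabs}. They play the part of subgrids.

\subsection{Dependence on the step}

The step enters the Weyl inequality and the order of the Gowers norm. The density increment itself comes from a statement about bipartite graphs, and its size is independent of the step. This is why the exponent $1/40$ is absolute. We have not tried to optimise it.

\subsection{Longer configurations}\label{sec:longer}

The method uses that $a^nx$ and $b^nx$ are each determined by a line and a height, and that only two families of lines occur. With a third generator, the configuration includes corners in $\Z^3$, where graphs must be replaced by hypergraphs. With general polynomial sequences in place of $a^n$ and $b^n$, the description by lines and heights is lost. We obtain no bound in either case.

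\subsection{Notation}

The letters $C$ and $c$ denote large and small positive constants which may change from line to line. They, and all implied constants, depend only on $s$ unless we say otherwise. A function is \emph{$1$-bounded} if it takes values in $[-1,1]$. Measures on $F$ are finitely supported. We write $\mu(f)=\sum_x\mu(x)f(x)$, $\|\mu\|=\sum_x|\mu(x)|$, and $\gamma\mu$ for the image of $\mu$ under left multiplication by $\gamma$. We often use the inequality
\begin{equation}\label{eq:sqrt}
\|\sqrt\mu-\sqrt{\mu'}\|_{\ell^2}^2\leq\|\mu-\mu'\|.
\end{equation}

\section{The geometry of the free nilpotent group}

Let $K$ be the kernel of $\hgt$. For a positive integer $r$, let $D_r$ be the endomorphism of $F$ with $D_r(a)=a^r$ and $D_r(b)=b^r$.

The logarithm embeds $F$ in the free nilpotent real Lie algebra $\mathfrak f=\mathfrak f_1\oplus\dots\oplus\mathfrak f_s$ on $\log a,\log b$. There $D_r$ acts on $\mathfrak f_j$ as multiplication by $r^j$. Let $\Lambda$ be the Lie ring generated by $\log a$ and $\log b$, which is a graded lattice in $\mathfrak f$. We use three standard facts; see \cite[\S5.4]{CG} for the first and \cite{Bass,Gui} for the others.
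\begin{itemize}
\item[(F1)] There is a positive integer $m_0$ with $m_0\Lambda\subset\log F\subset m_0^{-1}\Lambda$.
\item[(F2)] If $\xi_j\in\mathfrak f_j$ are the components of $\log\gamma$, then $|\gamma|\asymp\max_j\|\xi_j\|^{1/j}$.
\item[(F3)] There is an integer $D$ such that $|B(R)|\asymp R^D$ for $R\geq1$.
\end{itemize}
Writing elements of $F$ as $a^hk$ with $k\in K$, we deduce from (F3) that
\begin{equation}\label{eq:Kgrowth}
|K\cap B(R)|\asymp R^{D-1}.
\end{equation}

Let $F_s$ be the last non-trivial term of the lower central series. It is central, and $D_t(z)=z^{t^s}$ for $z\in F_s$. By (F2),
\begin{equation}\label{eq:distort}
|z^j|\ll_z|j|^{1/s}\qquad(z\in F_s,\ j\in\Z).
\end{equation}
Suppose that $s\geq2$, and let $\mathcal D$ be the finite set of iterated commutators of weight $s-1$ in $a,b$. The elements $[a,d]$ and $[b,d]$ with $d\in\mathcal D$ generate $F_s$; we call them the \emph{basic} elements. By (F2), each $z\in F_s$ is a product of $O(|z|^s)$ basic elements and their inverses. The quotient $F/F_s$ is free nilpotent of step $s-1$.

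\begin{lemma}[Almost invariant measures]\label{lem:tent}
Let $H$ be $F$ or $K$, let $R\geq1$, and let $\sigma_{H,R}$ be the probability measure on $H$ proportional to $\max(R-|x|,0)$. Then $\|\gamma\sigma_{H,R}-\sigma_{H,R}\|\ll|\gamma|/R$ for all $\gamma\in H$.
\end{lemma}

\begin{proof}
Translation by $\gamma$ changes the function $\max(R-|x|,0)$ by at most $|\gamma|$, at no more than $2|H\cap B(R)|$ points. Its sum is at least $\frac12R|H\cap B(R/2)|$. Now apply (F3) or \eqref{eq:Kgrowth}.
\end{proof}

Put $m_1=s!\,m_0^2$.

\begin{lemma}[Conjugation]\label{lem:conj}
Let $r,Q$ be positive integers with $m_1r^s\mid Q$. Let $g\in\{a,b\}$, $|j|\leq2M$ and $Q|\gamma|\leq M$. Then $g^jD_Q(\gamma)g^{-j}=D_r(\gamma')$ for some $\gamma'\in F$ with
\[
|\gamma'|\ll M^{1-1/s}(Q|\gamma|)^{1/s}.
\]
If $\gamma\in K$ then $\gamma'\in K$.
\end{lemma}

\begin{proof}
The logarithm of the conjugate is $\sum_{i<s}\frac{j^i}{i!}(\operatorname{ad}\log g)^i\log D_Q(\gamma)$. By (F1) it lies in $Q(s!\,m_0)^{-1}\Lambda\subset m_0r^s\Lambda\subset D_r(m_0\Lambda)$, so $\gamma'$ exists. By (F2) its component in $\mathfrak f_n$ has size
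\[
\ll\sum_{i<n}M^i(Q|\gamma|)^{n-i}\ll M^{n-1}Q|\gamma|.
\]
The same bound holds for $\log\gamma'$, and (F2) gives the stated length. The last assertion follows on taking heights.
\end{proof}

\section{A Weyl inequality for nilpotent groups}

Hilbert spaces are complex and separable. When the representation $\pi$ is clear, we write $\gamma v$ for $\pi(\gamma)v$.

\begin{theorem}[Weyl inequality]\label{thm:weyl}
Let $\pi$ be a unitary representation of $F$ on $\HH$, let $0<\eps\leq1/2$ and let $M\geq1$. Suppose that $u,v$ have norm at most $1$ and satisfy
\[
\|au-u\|\leq1/M,\qquad\|bv-v\|\leq1/M,\qquad|\ip uv|\geq\eps.
\]
Then there are a positive integer $r\leq\eps^{-C}$ and a vector $w$ of norm at most $1$ such that
\[
\|a^rw-w\|\leq\eps^{-C}/M,\qquad\|b^rw-w\|\leq\eps^{-C}/M,\qquad|\ip vw|\geq\eps^C.
\]
\end{theorem}

The proof is by induction on $s$. We cancel the central character by tensoring with the conjugate representation, in the spirit of the treatment of vertical characters by Green and Tao \cite{GT}. We need the following form of \cite[Lemma 3.2]{GT}.

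\begin{vino}
Let $0<\kappa<1/2$ and $0<\eta\leq\kappa/4$. If $\|n\theta\|_{\R/\Z}\leq\eta$ for at least $\kappa J$ values of $n\in[J]$, then there is a positive integer $t\ll\kappa^{-O(1)}$ with $\|t\theta\|_{\R/\Z}\ll\eta\kappa^{-O(1)}/J$.
\end{vino}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
We may assume that $M$ exceeds any fixed power of $1/\eps$, since otherwise $r=1$ and $w=v$ will do. When $s=1$, take $r=1$ and $w=\E_{0\leq j<J}b^ju$, where $J=\lfloor\eps M/2\rfloor$. Then $\|aw-w\|\leq1/M$, $\|bw-w\|\leq2/J$ and $|\ip vw|\geq\eps/2$. From now on let $s\geq2$.

\medskip
\noindent\emph{Step 1: the central characters are nearly rational.}
Decompose $\pi$ as a direct integral $\int^\oplus\pi_\xi\,d\xi$ over the characters $\xi$ of $F_s$, so that $\pi_\xi(z)$ is the scalar $\xi(z)$ for $z\in F_s$. Put $p(\xi)=\|u_\xi\|^2+\|v_\xi\|^2$. Call $\xi$ \emph{good} if $p(\xi)>0$ and
\[
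|\ip{u_\xi}{v_\xi}|\geq\tfrac14\eps p(\xi),\qquad\|au_\xi-u_\xi\|^2+\|bv_\xi-v_\xi\|^2\leq\frac{4p(\xi)}{\eps M^2}.
\]
The $\xi$ failing the first inequality contribute at most $\eps/2$ to $\int|\ip{u_\xi}{v_\xi}|$. Those failing the second have $\int p\leq\eps/2$, so they contribute at most $\eps/4$. Hence the good $\xi$ contribute at least $\eps/4$.

Fix a good $\xi$, and let $u',v'$ be $u_\xi,v_\xi$ divided by $p(\xi)^{1/2}$. The representation $\pi_\xi\otimes\overline{\pi_\xi}$ factors through $F/F_s$. The vectors $U=u'\otimes\overline{u'}$ and $V=v'\otimes\overline{v'}$ have inner product at least $\eps^2/16$. They are moved by at most $4\eps^{-1/2}/M$ by $a$ and $b$ respectively. By induction there are $r\leq\eps^{-C}$ and $W$ of norm at most $1$ such that $|\ip VW|\geq\kappa$, where $\kappa=\eps^C$, and
\[
\|D_r(\gamma)W-W\|\leq\eps^{-C}|\gamma|/M\qquad(\gamma\in F/F_s).
\]

Let $d\in\mathcal D$ and $g=D_r(d)$. Applying \eqref{eq:distort} in $F/F_s$, we find that $\|g^jW-W\|\leq\kappa/2$ for $|j|\leq J$, with some integer $J\geq\eps^CM^{s-1}$. Therefore $\|\E_{j\in[J]}g^jV\|\geq\kappa/2$, which is to say that
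\[
\E_{j,j'\in[J]}|\ip{g^{j-j'}v'}{v'}|^2\geq\kappa^2/4.
\]
It follows that $|\ip{g^nv'}{v'}|\geq\kappa/3$ for $\gg\kappa^2J$ values of $n\in[J]$.

The commutator $[b,g]=[b,d]^{r^{s-1}}$ is central. Write $\xi([b,g])=e^{2\pi i\theta}$. Since $bg^n=[b,g]^ng^nb$, we have
\[
\ip{g^nv'}{v'}=\ip{bg^nv'}{bv'}=e^{2\pi in\theta}\ip{g^nbv'}{bv'}=e^{2\pi in\theta}\ip{g^nv'}{v'}+O(\eps^{-1/2}/M).
\]
Thus $\|n\theta\|_{\R/\Z}\leq\eps^{-C}/M$ for $\gg\kappa^2J$ values of $n\in[J]$. By Vinogradov's lemma, some power of $\xi([b,d])$, with positive exponent at most $\eps^{-C}$, is within $\eps^{-C}M^{-s}$ of $1$. Exchanging the roles of $(a,u)$ and $(b,v)$ gives the same conclusion for $\xi([a,d])$.

Multiply together these boundedly many exponents. We find that every good $\xi$ lies in one of the sets
\[
\Xi_t=\{\xi:|\xi(z)^t-1|\leq\eps^{-C}M^{-s}\text{ for all basic }z\},\qquad1\leq t\leq\eps^{-C}.
\]
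Choose $t$ with $\int_{\Xi_t}|\ip{u_\xi}{v_\xi}|\geq\eps^C$, and let $\HH_0$ be the invariant subspace corresponding to $\Xi_t$. Let $v_0$ be the projection of $v$ to $\HH_0$. Let $u_0$ be the projection of $u$, with each $u_\xi$ multiplied by a phase which makes $\ip{u_\xi}{v_\xi}$ non-negative. Finally let $\pi'=\pi\circ D_t$, acting on $\HH_0$. Then, for some constant $C_1$,
\begin{equation}\label{eq:reduced}
\ip{u_0}{v_0}\geq\eps^{C_1},\qquad\|\pi'(a)u_0-u_0\|,\ \|\pi'(b)v_0-v_0\|\leq\eps^{-C_1}/M.
\end{equation}
Since each $z\in F_s$ is a product of $O(|z|^s)$ basic elements and their inverses, we may also assume that
\begin{equation}\label{eq:central}
\|\pi'(z)-I\|\leq\eps^{-C_1}(|z|/M)^s\qquad(z\in F_s).
\end{equation}

\medskip
\noindent\emph{Step 2: passage to the quotient.}
By \eqref{eq:central}, $\pi'$ behaves like a representation of $F/F_s$ on words somewhat shorter than $M$. We compare it with a genuine one. Let $\eta$ be a large power of $\eps$, to be chosen below, and put
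\[
R=\eta\eps^{C_1}M,\qquad L=\lfloor\eta^2R\rfloor,\qquad\chi=\sqrt{\sigma_{F/F_s,R}}.
\]
For $x\in F/F_s$ choose a lift $\tilde x\in F$ of the same length. Let $\lambda$ be the left regular representation of $F/F_s$ on $\ell^2(F/F_s;\HH_0)$, and define an isometry $\Phi$ from $\HH_0$ into this space by
\[
(\Phi f)(x)=\chi(x)\,\pi'(\tilde x)^{-1}f.
\]

Let $\gamma\in F$ with $|\gamma|\leq L$, and write $y=\gamma^{-1}x$. The values of $\lambda(\gamma)\Phi f$ and $\Phi\pi'(\gamma)f$ at $x$ are $\chi(y)\pi'(\tilde y^{-1})f$ and $\chi(x)\pi'(\tilde x^{-1}\gamma)f$. The element $\tilde y\tilde x^{-1}\gamma$ lies in $F_s$, and has length at most $4R$ if $\chi(x)\neq0$. So Lemma \ref{lem:tent}, \eqref{eq:sqrt} and \eqref{eq:central} give
\begin{equation}\label{eq:intertwine}
\|\lambda(\gamma)\Phi-\Phi\pi'(\gamma)\|\ll\eta,\qquad\|\Phi^*\lambda(\gamma)-\pi'(\gamma)\Phi^*\|\ll\eta\qquad(|\gamma|\leq L).
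\end{equation}
Here the second bound is the adjoint of the first, applied to $\gamma^{-1}$.

Put $u_1=\E_{0\leq j<L}\lambda(a^j)\Phi u_0$ and $v_1=\E_{0\leq j<L}\lambda(b^j)\Phi v_0$. By \eqref{eq:reduced} and \eqref{eq:intertwine} these are within $O(\eta)$ of $\Phi u_0$ and $\Phi v_0$. So $|\ip{u_1}{v_1}|\geq\eps^{C_1}/2$ if $\eta$ is small enough. They are moved by at most $2/L$ by $\lambda(a)$ and $\lambda(b)$ respectively. A second use of the induction hypothesis gives $r\leq\eps^{-C_2}$ and $w_1$ of norm at most $1$ with
\[
|\ip{v_1}{w_1}|\geq\eps^{C_2},\qquad\|\lambda(D_r\gamma)w_1-w_1\|\leq\eps^{-C_2}|\gamma|/L\quad(\gamma\in F).
\]
The constant $C_2$ does not depend on $\eta$.

Let $w_2=\Phi^*w_1$ and $L_1=\eta\eps^{C_2}L$. By \eqref{eq:intertwine} we have $\|\pi'(D_r\gamma)w_2-w_2\|\ll\eta$ whenever $|\gamma|\leq L_1$. Hence the vector
\[
w=\sum_\gamma\sigma_{F,L_1}(\gamma)\,\pi'(D_r\gamma)w_2\in\HH_0
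\]
is within $O(\eta)$ of $w_2$, and $|\ip vw|=|\ip{v_0}w|\geq\eps^{C_2}-O(\eta)$. We now fix $\eta=\eps^C$ so that this is at least $\eps^{C_2}/2$. By Lemma \ref{lem:tent}, $\pi(a^{tr})$ and $\pi(b^{tr})$ move $w$ by $O(1/L_1)\leq\eps^{-C}/M$. This proves the theorem, with $tr$ in place of $r$.
\end{proof}

\section{Slabs and their splitting}

\begin{definition}[Slab]
Let $P$ be an arithmetic progression of length $M$ and common difference $q\geq1$. A \emph{slab} over $P$ is a measure $\mu=\E_{h\in P}\mu_h$, where $\mu_h$ is a probability measure on the elements of height $h$, and
\[
\|a^q\mu_h-\mu_{h+q}\|\leq M^{-2},\qquad\|b^q\mu_h-\mu_{h+q}\|\leq M^{-2}\qquad(h,h+q\in P).
\]
We call $M$ its \emph{length}.
\end{definition}

\begin{definition}[Decomposition]
A \emph{decomposition} of a slab $\mu$ is a random slab $\mu'$ taking finitely many values. Its \emph{error} is $\|\E\mu'-\mu\|$, and its \emph{length} is the least length of a value of $\mu'$.
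\end{definition}

Slabs exist. Take $\mu_h=a^h\sigma_{K,R}$ for $0\leq h<M$, with $R=CM^3$. The element $a^{-h-1}ba^h$ lies in $K$ and has length at most $2M$. So Lemma \ref{lem:tent} shows that
\begin{equation}\label{eq:initial}
\text{there is a slab of length $M$ supported on $B(CM^3)$.}
\end{equation}
If $P'\subset P$ is a subprogression, then $\E_{h\in P'}\mu_h$ is again a slab. Indeed, if $P'$ has length $M'\geq2$ and common difference $qr$, then $M\geq r(M'-1)+1\geq\sqrt r\,M'$, so that $rM^{-2}\leq(M')^{-2}$.

When working with a fixed slab we write $P=\{h_0+qj:0\leq j<M\}$ and $\gamma\cdot x=D_q(\gamma)x$. We let $F$ act unitarily on $\ell^2(F)$ by $(\gamma f)(x)=f(\gamma^{-1}\cdot x)$. For $g\in\{a,b\}$ the definition of a slab gives
\begin{equation}\label{eq:slab}
\|g\cdot\mu-\mu\|\leq3/M,\qquad\|g^j\cdot\mu_h-\mu_{h+qj}\|\leq1/M\quad(h,h+qj\in P).
\end{equation}

If $\lambda$ is a probability measure on $a$-lines or on $b$-lines, let $\lambda\otimes P$ be the law of $\ell(h)$, where $\ell$ has law $\lambda$ and $h$ is independent and uniform on $P$. By \eqref{eq:slab}, if $\lambda$ is the law under $\mu$ of the $a$-line (or $b$-line) through $x$, then $\|\lambda\otimes P-\mu\|\leq1/M$.

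\begin{proposition}[Splitting]\label{prop:split}
Let $0<\eps\leq1/2$, and let $\mu$ be a slab over $P$ of length $M\geq\exp(\eps^{-C})$. There are a partition of $P$ into progressions, a random probability measure $\lambda_a$ on $a$-lines, and a random probability measure $\lambda_b$ on $b$-lines, with the following properties.
\begin{itemize}
\item[(i)] Let $P'$ be an independent random part of the partition, chosen with probability proportional to its size. Then $\lambda_a\otimes P'$ and $\lambda_b\otimes P'$ are decompositions of $\mu$ with error at most $M^{-c}$ and length at least $M^c$.
\item[(ii)] For every $1$-bounded $a$-function $u$ and $1$-bounded $b$-function $v$,
\[
|\mu(uv)|\leq\bigl(\E\lambda_a(u)^2\bigr)^{1/2}\bigl(\E\lambda_b(v)^2\bigr)^{1/2}+\eps.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $r_0\leq\eps^{-C}$ be an integer bounding $r$ in Theorem \ref{thm:weyl}, when that theorem is applied with $\eps/8$. Put
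\[
Q=m_1(r_0!)^s,\quad Q'=m_1Q^s,\quad R=M^{1-1/(2s)},\quad T=M^{1-1/(3s^2)},\quad L=\lceil M^{1/(10s)}\rceil.
\]
Our assumption on $M$ ensures that $Q'\leq M^{1/(100s)}$. Partition $P$ into progressions of common difference $qQ'$ and length between $L$ and $2L$. We construct $\lambda_b$; the construction of $\lambda_a$ is symmetric.

Let $k$ have law $\sigma_{K,R}$, and put $k_j=b^jD_Q(k)b^{-j}$. By Lemma \ref{lem:conj},
\begin{equation}\label{eq:kj}
k_j\in D_r(K\cap B(T))\qquad\text{for all }|j|\leq2M\text{ and }1\leq r\leq r_0.
\end{equation}
Define a permutation $\tau_k$ of $\hgt^{-1}(P)$ by $\tau_k(x)=k_j\cdot x$ when $\hgt(x)=h_0+qj$. It preserves heights. It carries the points of a $b$-line $m$ to points of the $b$-line through $D_Q(k)\cdot m(h_0)$. Let $\lambda^m$ be the law of this last line as $k$ varies. We take $\lambda_b=\lambda^{m_x}$, where $x$ has law $\mu$.

We first check that $\lambda^m\otimes P'$ is a slab. Its component at height $h_0+qj$ is the law of $b^jD_Q(k)\cdot m(h_0)$, so the condition on $b$ holds exactly. For the condition on $a$, we have
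\[
a^{Q'}b^j=b^{j+Q'}\,\bigl(b^{-j}D_{Q'}(b^{-1}a)b^j\bigr)=b^{j+Q'}D_Q(k'),
\]
where $k'\in K$ and $|k'|\ll Q'M^{1-1/s}$, by Lemma \ref{lem:conj}. By Lemma \ref{lem:tent} the error is $O(Q'M^{-1/(2s)})$, which is at most $(2L)^{-2}$.

Next, take $r=1$ in \eqref{eq:kj}, and apply the slab condition to one letter of $k_j$ at a time. This shows that $\tau_k$ moves $\mu_{h_0+qj}$ by at most $T/M^2$ whenever $T\leq j<M-T-1$. Therefore
\begin{equation}\label{eq:tau}
\|\mu\circ\tau_k-\mu\|\ll T/M.
\end{equation}
Since $\E\lambda_b$ is the law of the $b$-line through $\tau_k(x)$, we get $\|(\E\lambda_b)\otimes P-\mu\|\ll T/M$. This proves (i).

For a $b$-function $v$, let $\Pi_bv$ be the $b$-function equal to $\lambda^m(v)$ on each line $m$. On $\hgt^{-1}(P)$ we have $\Pi_bv=\E_k\,v\circ\tau_k$.

\begin{claim}
For $u,v$ as in \textup{(ii)} we have $|\mu(u(v-\Pi_bv))|\leq\eps/2$.
\end{claim}

Apply the claim, and then its analogue for $a$ to the pair $u,\Pi_bv$. This gives $|\mu(uv)|\leq|\mu(\Pi_au\,\Pi_bv)|+\eps$, and (ii) follows by Cauchy--Schwarz.

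Suppose that the claim fails. The vectors $U=u\sqrt\mu$ and $V=\frac12(v-\Pi_bv)\sqrt\mu$ in $\ell^2(F)$ then have $|\ip UV|>\eps/4$. By \eqref{eq:sqrt} and \eqref{eq:slab}, both $\|a^iU-U\|$ and $\|b^iV-V\|$ are at most $(3i/M)^{1/2}$. With $J=\lfloor\eps^2M/1000\rfloor$, the averages $\E_{0\leq i<J}a^iU$ and $\E_{0\leq i<J}b^iV$ therefore have inner product at least $\eps/8$ in modulus. They are moved by at most $2/J$ by $a$ and $b$ respectively. Theorem \ref{thm:weyl} now gives $r\leq r_0$, a vector $w$ of norm at most $1$, and some $0\leq i<J$, such that $w'=b^{-i}w$ satisfies
\begin{equation}\label{eq:w}
|\ip V{w'}|\geq\eps^C,\qquad\|D_r(\gamma)w-w\|\leq\eps^{-C}|\gamma|/M\quad(\gamma\in F).
\end{equation}

We show that $w'$ is almost invariant under each $\tau_k$. As $\tau_k$ acts by a different group element at each height, we need a maximal estimate. For $\gamma\in K$ let $e_h(\gamma)$ be the norm of the part of $D_r(\gamma)w-w$ at height $h$. Then $e_h(\gamma^{-1})=e_h(\gamma)$ and $e_h(\gamma)\leq e_h(\gamma\gamma')+e_h(\gamma')$ for $\gamma'\in K$. Average over $\gamma'\in K\cap B(T)$, and use \eqref{eq:Kgrowth} and \eqref{eq:w}. We obtain
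\[
\sum_h\max_{\gamma\in K\cap B(T)}e_h(\gamma)^2\ll\E_{\gamma\in K\cap B(2T)}\sum_he_h(\gamma)^2\leq(\eps^{-C}T/M)^2.
\]
If $x$ has height $h_0+qj$ and $y=b^i\cdot x$, then $w'(x)=w(y)$ and $w'(\tau_kx)=w(k_{i+j}\cdot y)$. So \eqref{eq:kj} shows that $w'\circ\tau_k-w'$ has $\ell^2$-norm at most $\eps^{-C}T/M$ on $\hgt^{-1}(P)$. Together with \eqref{eq:tau} and \eqref{eq:sqrt}, this gives
\[
\ip{(v\circ\tau_k)\sqrt\mu}{w'}=\ip{(v\sqrt\mu)\circ\tau_k}{w'\circ\tau_k}+O(\eps^{-C}M^{-c})=\ip{v\sqrt\mu}{w'}+O(\eps^{-C}M^{-c}).
\]
Averaging over $k$ yields $|\ip V{w'}|\ll\eps^{-C}M^{-c}$, which contradicts \eqref{eq:w}.
\end{proof}

\section{A local inverse theorem}

For a real function $\psi$ supported on $[M]$, put $\Delta_t\psi(j)=\psi(j)\psi(j+t)$ and
\[
\|\psi\|_{U^d}^{2^d}=\sum_{j,t_1,\dots,t_d}\Delta_{t_1}\cdots\Delta_{t_d}\psi(j).
\]
We use \cite[Theorem 18.1]{Gow} in the form recorded in \cite[\S6]{Pre17}.

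\begin{gowers}
Let $\psi:[M]\to[-1,1]$ satisfy $\|\psi\|_{U^d}\geq\eps\|1_{[M]}\|_{U^d}$. Then $[M]$ has a partition into progressions $P_i$, of average length at least $c\eps^CM^{c\eps^C}$, with $\sum_i|\sum_{j\in P_i}\psi(j)|\geq c\eps^CM$. Here $c$ and $C$ depend only on $d$.
\end{gowers}

For $g:\Z\to F$ write $\partial_tg(j)=g(j)^{-1}g(j+t)$. Say that $g$ has \emph{degree at most $d$} if all its $(d+1)$-fold derivatives are trivial. By the Lazard--Leibman theorem (see \cite{LeiP} or \cite[\S6]{GT}), the sequence $a^{-j}b^j$ has degree at most $s$.

\begin{lemma}[van der Corput]\label{lem:vdc}
Let $g:\Z\to F$ have degree at most $d$. For any vector $V$ of norm at most $1$ in a unitary representation of $F$, and any $\psi:[M]\to\R$,
\[
\Bigl\|\sum_j\psi(j)g(j)V\Bigr\|^{2^{d+1}}\ll_dM^{2^{d+1}-d-2}\|\psi\|_{U^{d+1}}^{2^{d+1}}.
\]
\end{lemma}

\begin{proof}
If $d=0$ then $g$ is constant and the bound is clear. In general, expanding the square gives
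\[
\Bigl\|\sum_j\psi(j)g(j)V\Bigr\|^2\leq\sum_{|t|<M}\Bigl\|\sum_j\Delta_t\psi(j)\,\partial_tg(j)V\Bigr\|.
\]
Raise this to the power $2^d$, then apply H\"older's inequality and induction.
\end{proof}

For a function $f$ of one of the three types, define
\[
\|f\|_\mu=\sup|\mu(f\phi\phi')|,
\]
where $\phi$ and $\phi'$ range over the $1$-bounded functions of the other two types. In particular $|\mu(f)|\leq\|f\|_\mu$.

\begin{proposition}[Local inverse theorem]\label{prop:inverse}
Let $0<\eps\leq1/2$, and let $\mu$ be a slab of length $M\geq\exp(\eps^{-C})$. Let $f$ be a $1$-bounded function of one of the three types with $\|f\|_\mu\geq\eps$. Then $\mu$ has a decomposition $\mu'$, with error at most $M^{-\eps^C}$ and length at least $M^{\eps^C}$, such that $\E\mu'(f)^2\geq\eps^C$.
\end{proposition}

\begin{proof}
We have $|\mu(uvw)|\geq\eps$ for some $1$-bounded $a$-function $u$, $b$-function $v$ and height function $w$, one of which is $f$. Put $\phi(h)=\mu_h(uv)$, so that $|\E_{h\in P}w(h)\phi(h)|\geq\eps$. With $U=u\sqrt{\mu_{h_0}}$ and $V=v\sqrt{\mu_{h_0}}$, the estimates \eqref{eq:sqrt} and \eqref{eq:slab} give
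\[
\phi(h_0+qj)=\ip{a^jU}{b^jV}+O(M^{-1/2})=\ip U{a^{-j}b^jV}+O(M^{-1/2}).
\]
Identify $P$ with $[M]$. By Lemma \ref{lem:vdc}, every $1$-bounded $\psi$ satisfies
\[
|\E_{h\in P}\psi(h)\phi(h)|\ll\frac{\|\psi\|_{U^{s+1}}}{\|1_{[M]}\|_{U^{s+1}}}+M^{-1/2}.
\]
Take $\psi=w$ if $f$ is the height function, and $\psi=\phi$ otherwise. In both cases the left side is at least $\eps^2$.

Gowers's theorem therefore gives a partition of $P$ into progressions $P_i$, of average length at least $M^{2\kappa}$, such that
\[
\E_i|\E_{h\in P_i}\psi(h)|\geq\kappa.
\]
Here $\kappa=\eps^C$, and $i$ is chosen with probability $|P_i|/M$. The slabs $\mu^{(i)}=\E_{h\in P_i}\mu_h$ have mean $\mu$. Those of length less than $M^\kappa$ occur with probability at most $M^{-\kappa}$. We replace them by $\mu$ itself, which introduces an error of at most $2M^{-\kappa}$. The remaining indices contribute at least $\kappa/2$ to the last display.

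If $f=w$ then $\E_{h\in P_i}\psi(h)=\mu^{(i)}(f)$, and we are done. Otherwise $\E_{h\in P_i}\psi(h)=\mu^{(i)}(uv)$. Suppose that $f=u$, the case $f=v$ being symmetric. Apply Proposition \ref{prop:split} to each remaining $\mu^{(i)}$, with $\kappa/4$ in place of $\eps$. The decomposition $\mu'=\lambda_a\otimes P'$ of $\mu^{(i)}$ satisfies
\[
\bigl(\E\mu'(f)^2\bigr)^{1/2}=\bigl(\E\lambda_a(u)^2\bigr)^{1/2}\geq|\mu^{(i)}(uv)|-\kappa/4.
\]
Combining these decompositions and averaging over $i$ gives $\E\mu'(f)^2\geq\kappa^2/16$.
\end{proof}

\begin{definition}[Stability]
Let $E=X\cap Y\cap Z$ be a cell and let $0<\rho\leq1/4$. A slab $\mu$ of length $M$ is \emph{$\rho$-stable} for $E$ if every decomposition $\mu'$ with error at most $\rho^3$ and length at least $M^\rho$ satisfies
\[
\sum_{S\in\{X,Y,Z\}}\E\bigl(\mu'(S)-\mu(S)\bigr)^2<\rho.
\]
\end{definition}

\begin{lemma}\label{lem:stable}
Let $T=\lceil\rho^{-2}\rceil$. Every slab of length $M$ has a decomposition, with error at most $2\rho$ and length at least $M^{\rho^T}$, which is $\rho$-stable for $E$ with probability at least $1-6\rho$.
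\end{lemma}

\begin{proof}
Perform $T$ rounds. In each, replace every unstable slab by a decomposition witnessing its instability. Each replacement increases the expected value of the energy $\mu(X)^2+\mu(Y)^2+\mu(Z)^2$ by at least $\rho-6\rho^3\geq\rho/2$. If $p$ is the probability of instability at the end, then every round gains at least $p\rho/2$. The energy is at most $3$, so $p\leq6\rho$. The total error is at most $T\rho^3\leq2\rho$.
\end{proof}

\section{The density increment and final iteration}

In this section implied constants are absolute, except where marked. The constants $C$ and $c$ still depend on $s$.

For a real function $B$ on a product of two finite probability spaces, put
\[
\|B\|_\square^4=\E\,B(x,y)B(x',y)B(x,y')B(x',y'),\qquad\|B\|_\cut=\sup|\E\,B(x,y)u(x)v(y)|,
\]
where the supremum is over $1$-bounded $u$ and $v$. The graphs that we meet are sparse, so we need to compare these norms without losing a power of the density. The argument is a form of the densification of Conlon, Fox and Zhao \cite{CFZ}.

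\begin{lemma}\label{lem:dense}
Let $0<\gamma\leq1\leq H$. Suppose that $|B|\leq\nu\leq H$ and $\|\nu-1\|_\cut\leq\gamma^4/(100H^6)$. Then $\|B\|_\square^4\leq2$. If moreover $\|B\|_\square^4\geq\gamma$, then $\|B\|_\cut\geq\gamma^3/16$.
\end{lemma}

\begin{proof}
Put $\eta=\|\nu-1\|_\cut$. Replacing the four copies of $\nu$ by $1$ in turn gives $\|B\|_\square^4\leq\|\nu\|_\square^4\leq1+4H^3\eta\leq2$.

View $B$ as an integral operator, with singular values $\sigma=\sigma_1\geq\sigma_2\geq\cdots$, so that $\|B\|_\square^4=\sum\sigma_i^4$. Let $W(x,y)=\E_{x',y'}B(x,y')B(x',y')B(x',y)$. Then $\E W^2=\sum\sigma_i^6\leq2\sigma^2$. Also $W^2$ is an average of products $u(x)v(y)$ bounded by $H^6$. Hence, if $\|B\|_\square^4\geq\gamma$, then
\[
\gamma^2\leq(\E BW)^2\leq(\E\nu)(\E\nu W^2)\leq(1+\eta)(2\sigma^2+H^6\eta).
\]
It follows that $\sigma\geq\gamma/2$.

Take real functions $u,v$ of $L^2$-norm $1$ with $Bv=\sigma u$ and $B^*u=\sigma v$. Then $|u|,|v|\leq H/\sigma$. Moreover
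\[
\sigma|v(y)|\leq\E_x\nu(x,y)|u(x)|\leq1+\E_x(\nu(x,y)-1)|u(x)|,
\]
and the last term has $L^1$-norm at most $\eta H/\sigma$. So truncating $v$ at $\pm1/\sigma$ changes it by at most $\eta H/\sigma^2$ in $L^1$. The same holds for $u$. After both truncations,
\[
\E\,B(x,y)u(x)v(y)\geq\sigma-2\eta H^3/\sigma^3\geq\sigma/2.
\]
Therefore $\|B\|_\cut\geq\sigma^3/2\geq\gamma^3/16$.
\end{proof}

\begin{lemma}[Density increment]\label{lem:increment}
There is an absolute constant $c_0>0$ for which the following holds. Let $A\subset F$ be corner-free, and let $0<\theta\leq\min(\alpha,1/2)$. Suppose that $E$ is a cell, that $\mu$ is a slab of length $M\geq\exp\exp(\theta^{-C})$, and that
\[
\mu(A\cap E)\geq\alpha\mu(E)+\theta.
\]
Then there are a cell $E'$ and a slab $\mu'$ of length at least $M^{\exp(-\theta^{-C})}$ such that
\[
\mu'(A\cap E')\geq(\alpha+c_0\alpha^{40})\mu'(E')+c_0\alpha^{40}\theta.
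\]
\end{lemma}

\begin{proof}
Let $\eps=\theta^{C_0}$, where $C_0$ is a large absolute constant. Let $\rho=\eps^{C_1}$, where $C_1$ is large in terms of $s$. We may assume that $A\subset E=X\cap Y\cap Z$.

\medskip
\noindent\emph{Step 1: passing to a stable slab.}
The quantity $\mu(A)-\alpha\mu(E)$ is the integral of a $1$-bounded function. By Lemma \ref{lem:stable} it is at least $\theta-8\rho\geq\theta/2$ on some $\rho$-stable slab of length at least $M^{\exp(-\theta^{-C})}$. We rename this slab $\mu$, and write $P$ for its progression and $M$ for its length. The hypothesis on the original length lets us assume that $M\geq\exp(\rho^{-2})$. We have $\mu(E)\geq\theta/2$. Increasing $\alpha$ only strengthens the conclusion, so we may suppose that $\mu(A)=\alpha\mu(E)$.

Put $\beta_1=\mu(X)$, $\beta_2=\mu(Y)$, $\beta_3=\mu(Z)$ and $\beta=\beta_1\beta_2\beta_3$. Call a slab $\mu'$ \emph{uniform} if
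\[
\|1_X-\beta_1\|_{\mu'},\quad\|1_Y-\beta_2\|_{\mu'},\quad\|1_Z-\beta_3\|_{\mu'}\ \leq\ \eps.
\]
On a uniform slab, $X,Y,Z$ have measures within $\eps$ of $\beta_1,\beta_2,\beta_3$, and $\mu'(E)=\beta+O(\eps)$.

Let $\mu_a=\lambda_a\otimes P'$ and $\mu_b=\lambda_b\otimes P'$ be the decompositions given by Proposition \ref{prop:split}. Each of them is uniform with probability at least $1-\eps$. Otherwise one of the three conditions fails with probability at least $\eps/3$. Refining those slabs by Proposition \ref{prop:inverse} then gives a decomposition which contradicts stability, provided $C_1$ is large. The same argument, applied to the trivial decomposition, shows that $\mu$ is uniform. In particular
\[
\beta\geq\theta/4,\qquad\mu(A)\geq\alpha\beta/2.
\]
By the choice of $C_0$, the quantity $\eps$ is negligible compared with each power of $\alpha\beta$ that occurs below.

\medskip
\noindent\emph{Step 2: using the absence of corners.}
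For functions $\phi,\psi$ on $F$, put
\[
\mathcal T(\phi,\psi)(x)=\E_{h\in P}\,\phi(\ell_x(h))\,\psi(m_x(h)).
\]
Write $1_A=g_1+f_1=g_2+f_2$, where $g_1=\alpha\beta_21_X1_Z$ and $g_2=\alpha\beta_11_Y1_Z$. For $x\in A$ we have $\mathcal T(g_1,g_2)(x)=\alpha^2\beta$. On the other hand $\mathcal T(1_A,1_A)(x)\leq1/M$, since $A$ is corner-free. Hence
\[
|\mathcal T(f_1,1_A)+\mathcal T(g_1,f_2)|\geq\alpha^2\beta/2\quad\text{on }A.
\]
As $A\subset Z$, one of the pairs $(\phi,\psi)=(f_1,1_A)$ and $(\phi,\psi)=(g_1,f_2)$ satisfies
\begin{equation}\label{eq:large}
\mu\bigl(1_Z\mathcal T(\phi,\psi)^2\bigr)\gg\alpha^5\beta^3.
\end{equation}

For $h,h'\in P$, consider the $a$-function $u_{hh'}(x)=\phi(\ell_x(h))\phi(\ell_x(h'))$ and the $b$-function $v_{hh'}(x)=\psi(m_x(h))\psi(m_x(h'))$. They are $1$-bounded, and $\mathcal T(\phi,\psi)^2=\E_{h,h'}u_{hh'}v_{hh'}$. Use the uniformity of $\mu$ to replace $1_Z$ by $\beta_3$, and then apply Proposition \ref{prop:split}(ii) and Cauchy--Schwarz. The left side of \eqref{eq:large} is thus at most
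\[
\beta_3\bigl(\E\,\E_{h,h'}\lambda_a(u_{hh'})^2\bigr)^{1/2}\bigl(\E\,\E_{h,h'}\lambda_b(v_{hh'})^2\bigr)^{1/2}+2\eps.
\]
Regard $\phi$ as a function of an $a$-line and a height. By convexity,
\[
\E_{h,h'}\lambda_a(u_{hh'})^2=\E_{\ell,\ell'\sim\lambda_a}\bigl(\E_{h\in P}\phi(\ell(h))\phi(\ell'(h))\bigr)^2\leq\E_{P'}\|\phi\|^4_{\square(\lambda_a\otimes P')}.
\]
The same holds for $\psi$ and $\lambda_b$. Put $N_a=\beta_1^2\beta_2^4\beta_3^2$ and $N_b=\beta_1^4\beta_2^2\beta_3^2$, so that $\beta_3^2N_aN_b=\beta^6$. We conclude that
\begin{equation}\label{eq:product}
\E\|\phi\|_{\square(\mu_a)}^4\cdot\E\|\psi\|_{\square(\mu_b)}^4\gg\alpha^{10}N_aN_b.
\end{equation}

\medskip
\noindent\emph{Step 3: finding a discrepancy on a subcell.}
Suppose that $\mu_a=\lambda_a\otimes P'$ is uniform. Condition the line to lie in $X$ and the height to lie in $Z$. On the resulting product space, put
\[
B=\frac\phi{2\beta_2},\qquad\nu=\frac{1_Y+\beta_2}{2\beta_2}.
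\]
Then $|B|\leq\nu\leq1/\beta$, and uniformity gives $\|\nu-1\|_\cut\ll\eps/\beta$. Since $\phi$ is supported on $X\cap Z$, we have $\|\phi\|_{\square(\mu_a)}^4\asymp N_a\|B\|_\square^4$. By Lemma \ref{lem:dense} this is $O(N_a)$. The non-uniform slabs contribute at most $\eps$ to the mean, so $\E\|\phi\|_{\square(\mu_a)}^4\ll N_a$. In the same way $\E\|\psi\|_{\square(\mu_b)}^4\ll N_b$.

By \eqref{eq:product}, either $\E\|f_1\|_{\square(\mu_a)}^4\gg\alpha^{10}N_a$ or $\E\|f_2\|_{\square(\mu_b)}^4\gg\alpha^{10}N_b$. These cases are symmetric, and we assume the first. In view of the upper bound just proved, with probability $\gg\alpha^{10}$ the slab $\mu_a$ is uniform and $B=f_1/(2\beta_2)$ has $\|B\|_\square^4\gg\alpha^{10}$.

For each such slab, Lemma \ref{lem:dense} gives $\|B\|_\cut\gg\alpha^{30}$. Up to a factor of $4$, the cut norm is attained on indicator functions. So there are a set of lines $X'\subset X$ and a set of heights $Z'\subset Z$ with $|\mu_a(f_11_{X'}1_{Z'})|\gg\alpha^{30}\beta$. Put $E''=X'\cap Y\cap Z'$ and $f=1_A-\alpha1_E$. Uniformity gives $\mu_a(g_11_{X'}1_{Z'})=\alpha\mu_a(E'')+O(\eps)$, and therefore
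\begin{equation}\label{eq:disc}
|\mu_a(f1_{E''})|\gg\alpha^{30}\beta.
\end{equation}

\medskip
\noindent\emph{Step 4: making the discrepancy positive.}
Let $I(\mu_a)\geq0$ be the maximum of $\mu_a(f1_{E'})$ over all cells $E'\subset E$. The quantity $2I(\mu_a)-\mu_a(f)$ is always at least $I(\mu_a)$. When \eqref{eq:disc} holds it is also at least $-\mu_a(f1_{E''})$, because $E\setminus E''$ is a disjoint union of two cells. Hence it is non-negative, and it is $\gg\alpha^{30}\beta$ with probability $\gg\alpha^{10}$.

Since $\mu(f)=0$, we have $|\E\mu_a(f)|\leq M^{-c}$. It follows that $\E I(\mu_a)\gg\alpha^{40}\beta$. So there are a uniform value $\mu'$ of $\mu_a$ and a cell $E'\subset E$ with
\[
\mu'(A\cap E')-\alpha\mu'(E')\gg\alpha^{40}\beta.
\]
As $\mu'(E')\leq2\beta$ and $\theta\leq4\beta$, this is the required increment. The length of $\mu'$ is at least $M^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
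We may assume that $N$ is large in terms of $s$. By \eqref{eq:initial} there is a slab $\mu$ of length $M\geq cN^{1/3}$ supported on $B(N)$. Let $A$ be corner-free, with $\mu(A)=\delta>0$.

Start from the cell $E=F$, with $\alpha_0=\theta_0=\delta/2$ and $M_0=M$. Apply Lemma \ref{lem:increment} for as long as the current length satisfies $M_i\geq\exp\exp(\theta_i^{-C})$. This produces parameters
\[
\alpha_{i+1}=\alpha_i+c_0\alpha_i^{40},\qquad\theta_{i+1}=c_0\alpha_i^{40}\theta_i,\qquad\log M_{i+1}\geq\exp(-\theta_i^{-C})\log M_i.
\]
Every $\alpha_i$ is less than $1$, and $\alpha_i$ doubles within $O(\alpha_i^{-39})$ steps. So the process stops at some $t\ll\delta^{-39}$, and
\[
\log(1/\theta_t)\ll\delta^{-39}\log(2/\delta)\ll\delta^{-40}.
\]
At this point the condition on the length fails, which gives
\[
\log\log M-t\,\theta_t^{-C}\leq\theta_t^{-C}.
\]
Therefore $\log\log\log N\ll_s\delta^{-40}$.
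\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AS74} M. Ajtai and E. Szemer\'edi, \emph{Sets of lattice points that form no squares}, Studia Sci. Math. Hungar. 9 (1974).

\bibitem{AltS} D. Altman and M. Sawhney, \emph{On polynomial progressions via transference}, arXiv:2506.13010.

\bibitem{Bass} H. Bass, \emph{The degree of polynomial growth of finitely generated nilpotent groups}, Proc. London Math. Soc. 25 (1972).

\bibitem{BL96} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).

\bibitem{BL02} V. Bergelson and A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002).

\bibitem{BL03} V. Bergelson and A. Leibman, \emph{Topological multiple recurrence for polynomial configurations in nilpotent groups}, Adv. Math. 175 (2003).

\bibitem{BL04} V. Bergelson and A. Leibman, \emph{Failure of the Roth theorem for solvable groups of exponential growth}, Ergodic Theory Dynam. Systems 24 (2004).

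\bibitem{BGS} B. Bychawski, B. G{\l}owacki and I. Spyrydonov, \emph{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.

\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).

\bibitem{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.

\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).

\bibitem{Gre} B. Green, \emph{Finite field models in additive combinatorics}, in Surveys in Combinatorics 2005, Cambridge University Press.

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{Gui} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).

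\bibitem{IMMS} A. D. Ionescu, \'A. Magyar, M. Mirek and T. Z. Szarek, \emph{Polynomial averages and pointwise ergodic theorems on nilpotent groups}, Invent. Math. 231 (2023).

\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, arXiv:2504.07006.

\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Corners with polynomial side length}, arXiv:2407.08637.

\bibitem{Lei98} A. Leibman, \emph{Multiple recurrence theorem for measure preserving actions of a nilpotent group}, Geom. Funct. Anal. 8 (1998).

\bibitem{LeiP} A. Leibman, \emph{Polynomial sequences in groups}, J. Algebra 201 (1998).

\bibitem{OAI} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, 2026, github.com/openai/math.

\bibitem{Pel} S. Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020).

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

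\bibitem{Pre17} S. Prendiville, \emph{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal. 2017:5.

\bibitem{Shk1} I. D. Shkredov, \emph{On a problem of Gowers}, Izv. Math. 70 (2006).

\bibitem{Shk2} I. D. Shkredov, \emph{On a generalization of Szemer\'edi's theorem}, Proc. London Math. Soc. 93 (2006).

\bibitem{ZK} P. Zorin-Kranich, \emph{A nilpotent IP polynomial multiple recurrence theorem}, J. Anal. Math. 123 (2014).

\end{thebibliography}
\end{document}
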